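\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\KL}{\mathcal{KL}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
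\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}

\title{Brittle fracture in nonlinearly elastic plates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $\Gamma$-limit of the frame indifferent Griffith energy of a thin plate, in every dimension, with arbitrary cracks and without regularizing terms. According to the ratio between toughness and stiffness, the limit is the brittle Kirchhoff-Love model of Almi and Tasso, a brittle von K\'arm\'an model, or a brittle Kirchhoff model. The proofs rest on two rigidity theorems for deformations with jumps, which hold in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

We derive models for brittle plates from geometrically nonlinear elasticity. Let $n\ge2$, let $\om\subset\R^{n-1}$ be a bounded Lipschitz domain, and let $\Om_\rho:=\om\times(-\frac\rho2,\frac\rho2)$ be a plate of thickness $\rho$. Following~\cite{FM}, the energy of a deformation $Y\in GSBV^2(\Om_\rho;\R^n)$ is
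\begin{equation}\label{e:F}
\mathcal F_\rho(Y):=\frac1{\eps^2}\int_{\Om_\rho}W(\nabla Y)\,\di x+\HH^{n-1}(J_Y)\,.
\end{equation}
The density $W$ is frame indifferent and vanishes on $SO(n)$, the jump set $J_Y$ is the crack, and $\eps^2=\eps_\rho^2$ is the ratio between toughness and stiffness. We study $\rho^{-1}\mathcal F_\rho$ as $\rho\to0$.

Without cracks, this problem leads to the hierarchy of plate theories of Friesecke, James, and M\"uller~\cite{FJM1,FJM2}. With cracks, the membrane regime is treated in~\cite{BF}. When the bulk term of~\eqref{e:F} is replaced by a \emph{linearized} elastic energy, the limit was found by Babadjian and Henao~\cite{BH} under an $L^\infty$-bound and by Almi and Tasso~\cite{AT} in general. It is
\begin{equation}\label{e:AT}
\frac12\int_{\Om_1}\C_0e(u)\cdot e(u)\,\di x+\HH^{n-1}(J_u)\,,
\end{equation}
on displacements of Kirchhoff-Love type. See~\cite{GG} for linear beams and~\cite{H} for Korn inequalities on linear brittle shells. For the nonlinear energy~\eqref{e:F} below the membrane regime, the only result we know is that of Schmidt~\cite{S}, for $n=2$, $\eps=\rho$, and deformations with a bounded gradient. It relies on the planar rigidity theorem of Friedrich and Schmidt~\cite{FS}, and the lack of such a theorem for $n=3$ is named in~\cite{S,FKZ} as the obstacle to a theory of brittle plates. The existing three-dimensional results concern voids or soft inclusions, and either restrict their geometry~\cite{SS} or penalize their curvature~\cite{FKZ}. In the related problem of bulk linearization, a second gradient is added to the energy~\cite{Fr}.

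We determine the limit of~\eqref{e:F} itself, for every $n\ge2$. In Theorem~\ref{t:small} we show that, if $\eps/\rho^2\to\kappa\in[0,+\infty)$, the $\Gamma$-limit is obtained from~\eqref{e:AT} by replacing the strain with
\[
e(u)+\frac\kappa2\nabla u_n\otimes\nabla u_n\,.
\]
Thus the main theorem of~\cite{AT} remains true without the assumption of linear elasticity whenever $\eps\ll\rho^2$, and the threshold $\rho^2$ is sharp. In Theorem~\ref{t:bend} we show that for $\eps=\rho$ the limit is Kirchhoff's bending energy plus the measure of the cracks and of the creases.

Two rigidity theorems are the core of the paper.
\begin{itemize}
\item Theorem~\ref{t:rig} states that the estimate of~\cite{FJM1} holds in $GSBV^2$ outside a set whose perimeter is at most $C\HH^{n-1}(J_y)$. The linear counterpart is due to Conti, Focardi, and Iurlano~\cite{CFI} for $n=2$ and to Cagnetti, Chambolle, and Scardia~\cite{CCS} in general. The case of zero elastic energy is contained in~\cite{CGP}.
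\item Theorem~\ref{t:sep} states that a region which separates from the rest of the body, by an amount much larger than the elastic strain, costs its full perimeter. The linear counterpart is due to Chambolle and Crismale~\cite{CC}. This gives the exact constant in the limit surface energy.
\end{itemize}
In the linear theory one integrates the strain along segments that miss the crack~\cite{CCF}. In the nonlinear theory this only shows that distances do not increase, since a fibre may buckle. For Theorem~\ref{t:rig} we obtain the opposite bound from segments in the deformed configuration, by means of a generalized inverse. The use of the inverse goes back to John~\cite{J}. We combine it with a Lipschitz truncation in the spirit of~\cite{Amb} and with a Whitney-type gluing, as is customary in the linear theory. For Theorem~\ref{t:sep} we show that a cheapest separation is flat and reproduces itself at half the scale, until the opening exceeds the scale and slicing applies. This iteration is reminiscent of the concentration property of~\cite{DMS}. In the dimension reduction, the cell decomposition and the difference quotients come from~\cite{FJM1}, with an $SBV$ closure argument as in~\cite{S}. A reduction of the surface estimate to rods by blow-up appears in~\cite{FKZ}.

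We close with the convergence of minimizers in Corollary~\ref{c:min}. We do not treat boundary conditions or the range $\rho^2\ll\eps\ll\rho$. As in~\cite{FKZ}, we assume quadratic growth of $W$, and we do not impose non-interpenetration.

\section{Preliminaries and notation}

We write $|E|$ for the Lebesgue measure, $\partial^*E$ for the reduced boundary, $P(E;U)$ for the perimeter in $U$, and $P(E)$ for the perimeter in the whole space. We set
\[
I:=(-\tfrac12,\tfrac12)\,,\qquad Q:=I^n\,,\qquad \dd(F):=\dist(F,SO(n))\,.
\]
For $x\in\R^n$ we write $x=(x',x_n)$, and $F''$ is the upper left $(n-1)\times(n-1)$ block of $F\in\M^n$. Vectors of $\R^{n-1}$ are also regarded as horizontal vectors of $\R^n$. A \emph{rigid motion} is an affine map with gradient in $SO(n)$. A sequence $f_k$ is \emph{bounded in measure} if $\limsup_k|\{|f_k|>M\}|\to0$ as $M\to\infty$. Subsequences are not relabeled.

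The jump set $J_f$ of a measurable function consists of the points where $f$ has two distinct finite one-sided approximate limits with respect to a hyperplane. It is countably rectifiable~\cite{DN}. We refer to~\cite{AFP,DM} for $GSBV$ and $GSBD$. The superscript $2$ means that the jump set has finite measure and that $\nabla f$, respectively $e(f)$, is in $L^2$. Both classes are vector spaces and are stable under multiplication by $\one_E$ if $E$ has finite perimeter. Their elements have one-sided traces on rectifiable sets. On almost every line with direction $\xi$, the function $f$, respectively $f\cdot\xi$, is piecewise $H^1$ and jumps only on $J_f$.

We use the following known results.

\smallskip\noindent\textbf{(R1)} \cite[Theorem 3.1]{FJM1}, \cite[Theorem 6]{FJM2}. Let $D$ be open and convex with $B_1(x_0)\subset D\subset B_\lambda(x_0)$. For $f\in H^1(D;\R^n)$ there is a rigid motion $a$ with $\|f-a\|_{H^1(D)}\le C(n,\lambda)\|\dd(\nabla f)\|_{L^2(D)}$.

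\smallskip\noindent\textbf{(R2)} \cite{CT}, after a truncation. Let $U$ be bounded, open, and convex, and let $y\in GSBV^2(U;\R^n)$. There are compact sets $K_k\subset\overline U$ and maps $y_k\in W^{2,\infty}(U\setminus K_k;\R^n)$ such that $y_k\to y$ in measure, $\nabla y_k\to\nabla y$ in $L^2$, and $\limsup_k\HH^{n-1}(K_k)\le\HH^{n-1}(J_y)$.

\smallskip\noindent\textbf{(R3)} \cite[Theorem 4.36]{AFP}, \cite[Theorem 11.3]{DM}. Let $f_k\in GSBV^2$ be bounded in measure, with $\|\nabla f_k\|_{L^2}$ and the measure of $J_{f_k}$ bounded. Then a subsequence converges in measure to some $f\in GSBV^2$, and $\nabla f_k\rightharpoonup\nabla f$ in $L^2$. The same holds in $GSBD^2$ with $e(f_k)$ in place of $\nabla f_k$.

\smallskip\noindent\textbf{(R4)} \cite[Theorem 1.2 and Remark 4.3]{CCS}. Let $D\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain and $w\in GSBD^2(D)$. Then $w$ agrees with an $H^1(D)$ function outside a set $Z\subset D$ with $P(Z)\le c\,\HH^{d-1}(J_w)$. The constant is invariant under dilations and depends only on the Lipschitz character of $D$.

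\smallskip
Let $\Om:=\om\times I$ and $\phi_\rho(\nu):=|(\nu',\nu_n/\rho)|$. Let $e^\rho(u)$ be obtained from $e(u)$ by dividing the entries $(\alpha,n)$ and $(n,\alpha)$, $\alpha<n$, by $\rho$ and the entry $(n,n)$ by $\rho^2$. As in~\cite{AT}, set
\[
\KL(\Om):=\{u\in GSBD^2(\Om):\ e(u)e_n=0\text{ in }\Om,\ (\nu_u)_n=0\text{ on }J_u\}\,.
\]

\noindent\textbf{(R5)} \cite[Proposition 3.1]{AT}. If $u_\rho\in GSBD^2(\Om)$ converges in measure to $u$ as $\rho\to0$, and $\|e^\rho(u_\rho)\|_{L^2}+\int_{J_{u_\rho}}\phi_\rho(\nu_{u_\rho})\,\di\HH^{n-1}$ is bounded, then $u\in\KL(\Om)$ and $e(u_\rho)\rightharpoonup e(u)$ in $L^2$.

\smallskip\noindent\textbf{(R6)} \cite[Theorem 3.2]{AT}. Every $u\in\KL(\Om)$ has the form
\begin{equation}\label{e:KL}
u(x)=\big(\overline u(x')-x_n\psi(x'),\,v(x')\big)\,,
\end{equation}
where $\overline u,\psi\in GSBD^2(\om)$ and $\psi$ is the approximate gradient of $v$. Moreover $J_u=(J_{\overline u}\cup J_v\cup J_\psi)\times I$ up to a null set.

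\smallskip
For any measurable $u$ of the form~\eqref{e:KL} we denote by $\Gamma_u\subset\om$ the jump set of the triple $(\overline u,v,\psi)$. If $u\in\KL(\Om)$, the existence of traces of $\overline u$, $\psi$, and $u$ shows that $\Gamma_u=J_{\overline u}\cup J_v\cup J_\psi$ up to a null set. Hence $\HH^{n-1}(J_u)=\HH^{n-2}(\Gamma_u)$.

We also need some elementary facts. If $a$ is affine and $E\subset B_r(x)$ has measure at least $cr^n$, then
\begin{equation}\label{e:aff}
\|a\|_{L^\infty(B_r(x))}+r|\nabla a|\le C(n,c)\|a\|_{L^\infty(E)}\,.
\end{equation}
If the norms of affine maps $a_k$ diverge, then $|a_k|\to\infty$ in measure on bounded sets. Finally, let $D$ be convex with diameter at most $\ell$, let $g\ge0$, and let $\Sigma$ be covered by balls of radii $r_i$. Fixing $q-p$ and integrating first in $p$, one finds
\begin{align}
\int_D\int_D\int_{[p,q]}g\,\di\HH^1\,\di p\,\di q&\le C\ell^{n+1}\int_Dg\,\di x\,,\label{e:seg1}\\
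\big|\{(p,q)\in D\times D:[p,q]\cap\Sigma\ne\emptyset\}\big|&\le C\ell^{n+1}\sum_ir_i^{n-1}\,.\label{e:seg2}
\end{align}
In~\eqref{e:seg2} the sum can therefore be replaced by $\HH^{n-1}(\Sigma\cap D)$.

\section{Setting of the problem and main results}

We assume that $W\colon\M^n\to[0,+\infty)$ is continuous, is $C^2$ near $\Id$, and satisfies
\begin{equation}\label{e:W}
W(RF)=W(F)\,,\qquad c\,\dd^2(F)\le W(F)\le C\,\dd^2(F)\qquad\text{for }R\in SO(n),\ F\in\M^n\,.
\end{equation}
The tensor $\C:=D^2W(\Id)$ vanishes on skew matrices and is positive definite on symmetric ones. For $G\in\M^{n-1}$ we put
\[
\C_0G\cdot G:=\min\{\C F\cdot F:\ F\in\M^n,\ F''=G\}\,.
\]
With $y(x):=Y(x',\rho x_n)$ and $\nabla_\rho y:=(\nabla'y\,|\,\rho^{-1}\partial_ny)$, the energy $\rho^{-1}\mathcal F_\rho(Y)$ becomes
\[
\mathcal G_\rho(y):=\frac1{\eps^2}\int_\Om W(\nabla_\rho y)\,\di x+\int_{J_y}\phi_\rho(\nu_y)\,\di\HH^{n-1}\,,
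\]
which we extend by $+\infty$ to measurable maps outside $GSBV^2(\Om;\R^n)$. The rescaled displacement $u$ and its energy are defined by
\begin{equation}\label{e:u}
y(x)=(x',\rho x_n)+\eps\big(u'(x),\rho^{-1}u_n(x)\big)\,,\qquad\E_\rho(u):=\mathcal G_\rho(y)\,.
\end{equation}
Note that $e^\rho(u)=\eps^{-1}\sym(\nabla_\rho y-\Id)$.

Before describing the limits, we state the two rigidity theorems.

\begin{theorem}\label{t:rig}
Let $U\subset\R^n$ be bounded, open, and convex. There is $C>0$ such that for every $y\in GSBV^2(U;\R^n)$ there are a set $Z\subset U$ and a rigid motion $a$ with
\[
P(Z)\le C\HH^{n-1}(J_y)\,,\qquad\int_{U\setminus Z}|y-a|^2+|\nabla y-\nabla a|^2\,\di x\le C\int_U\dd^2(\nabla y)\,\di x\,.
\]
\end{theorem}

By the isoperimetric inequality, also $|Z|\le C\HH^{n-1}(J_y)^{n/(n-1)}$.

\begin{theorem}\label{t:sep}
Let $U\subset\R^n$ be bounded and open. Let $y_k\in GSBV^2(U;\R^n)$ and $\eps_k>0$ satisfy
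\begin{equation}\label{e:adm}
\sup_k\Big(\HH^{n-1}(J_{y_k})+\eps_k^{-2}\int_U\dd^2(\nabla y_k)\,\di x\Big)<+\infty\,,
\end{equation}
and let $a_k$ be rigid motions. Along a subsequence, there is $E\subset U$ such that
\begin{equation}\label{e:att}
\frac{|y_k-a_k|}{\eps_k}\ \text{ is bounded in measure on $E$ and tends to $+\infty$ in measure on $U\setminus E$}\,,
\end{equation}
and $P(E;U)\le\liminf_k\HH^{n-1}(J_{y_k})$.
\end{theorem}

In the von K\'arm\'an regime only the sum $e(u)''+\frac\kappa2\nabla u_n\otimes\nabla u_n$ is square integrable, so we have to enlarge $\KL(\Om)$.

\begin{definition}
A measurable $u$ of the form~\eqref{e:KL} belongs to $\KL_*(\Om)$ if there are sets $B_j\subset\om$ of finite perimeter such that
\[
u\one_{B_j\times I}\in\KL(\Om)\,,\qquad|\om\setminus B_j|\to0\,,\qquad\HH^{n-2}\big((\om\cap\partial^*B_j)\setminus\Gamma_u\big)\to0\,.
\]
\end{definition}

For such $u$ the approximate derivatives $e(u)$ and $\nabla u_n=\psi$ exist a.e., by locality. For $\kappa\ge0$ we define
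\[
\E^\kappa_0(u):=\frac12\int_\Om\C_0\,\mathrm E_\kappa(u)\cdot\mathrm E_\kappa(u)\,\di x+\HH^{n-2}(\Gamma_u)\,,\qquad\mathrm E_\kappa(u):=e(u)''+\frac\kappa2\nabla u_n\otimes\nabla u_n\,,
\]
if $u\in\KL_*(\Om)$, and $\E_0^\kappa(u):=+\infty$ otherwise.

\begin{remark}
The functional $\E_0^0$ is finite exactly on $\KL(\Om)$, where it equals~\eqref{e:AT}. Indeed, if $\E^0_0(u)<+\infty$, then (R5) applies to the sequence $u\one_{B_j\times I}$, with any $\rho_j\to0$.
\end{remark}

\begin{theorem}\label{t:small}
Let $\eps_\rho/\rho^2\to\kappa\in[0,+\infty)$. Then $\E_\rho$ $\Gamma$-converges to $\E_0^\kappa$ with respect to convergence in measure. Moreover, if $\rho\to0$ and $u_\rho$ is bounded in measure with $\E_\rho(u_\rho)$ bounded, then a subsequence converges in measure.
\end{theorem}

For large deflections, let $\mathcal K(\om)$ be the set of $r\in GSBV^2(\om;\R^n)$ such that $\nabla r\in GSBV^2$ and $(\nabla r)^T\nabla r$ is the identity a.e. Let $b_r$ be the normal for which $F_r:=(\nabla r\,|\,b_r)\in SO(n)$, and let $\II_r:=(\nabla r)^T\nabla b_r$. We set
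\[
\mathcal G_0(y):=\frac1{24}\int_\om\C_0\II_r\cdot\II_r\,\di x'+\HH^{n-2}(J_r\cup J_{\nabla r})
\]
if $y(x)=r(x')$ with $r\in\mathcal K(\om)$, and $\mathcal G_0(y):=+\infty$ otherwise.

\begin{theorem}\label{t:bend}
Let $\eps_\rho=\rho$. Then $\mathcal G_\rho$ $\Gamma$-converges to $\mathcal G_0$ with respect to convergence in measure. Moreover, if $\rho\to0$ and $y_\rho$ is bounded in measure with $\mathcal G_\rho(y_\rho)$ bounded, then a subsequence converges in measure.
\end{theorem}

Boundedness in measure cannot be dropped, since a detached piece can be translated at no cost.

\section{Proofs of Theorems~\ref{t:rig} and~\ref{t:sep}}

We first prove Theorem~\ref{t:rig}. The main step is Proposition~\ref{p:poin}, an estimate without gradients. It uses the following covering lemma.

\begin{lemma}\label{l:cov}
Let $K\subset\R^n$ be compact, $s>\HH^{n-1}(K)$, and $\beta\in(0,1]$. There is a finite union $N\supset K$ of open balls, whose radii satisfy $\sum_ir_i^{n-1}\le C(n)s/\beta$, such that
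\[
\HH^{n-1}(K\cap B_r(x))\le\beta r^{n-1}\qquad\text{for all }x\notin N,\ r>0\,.
\]
\end{lemma}

\begin{proof}
Cover $K$ by finitely many open balls with $\sum r_i^{n-1}\le Cs$, and call $N_0$ their union. The balls $B_r(x)$ with $x\notin N_0$ that violate the inequality have radii bounded from above and away from zero. By Vitali's lemma they are covered by the fivefold enlargements of a disjoint subfamily. This subfamily is finite and satisfies $\sum r^{n-1}\le s/\beta$. Add the enlargements to $N_0$.
\end{proof}

\begin{proposition}\label{p:poin}
For $\lambda\ge1$ and $\sigma>0$ there are $\theta,C_\sigma>0$ with the following property. Let $D$ be open and convex with $B_1(x_0)\subset D\subset B_\lambda(x_0)$, let $K$ be compact with $\HH^{n-1}(K)\le\theta$, and let $y\in C^1(D\setminus K;\R^n)$ with $\eps:=\|\dd(\nabla y)\|_{L^2(D)}<+\infty$. Then there is a rigid motion $a$ such that
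\[
|\{x\in D:|y(x)-a(x)|>C_\sigma\eps\}|\le\sigma\,.
\]
\end{proposition}

\begin{proof}
Constants $c,C$ depend only on $n$ and $\lambda$. Put $h:=\dd(\nabla y)$ in $D\setminus K$ and $h:=0$ elsewhere. If $[p,q]\subset D\setminus K$, then $|y(p)-y(q)|\le\int_{[p,q]}(1+h)$. By~\eqref{e:seg1} and~\eqref{e:seg2}, for small $\theta$ there is $p$ such that $|y-y(p)|\le C(1+\eps)/\sigma$ outside a set of measure $\sigma$. This proves the claim when $\eps$ is larger than any fixed $\eps_0>0$. We may thus assume that $\eps$ is small. We write $o(1)$ for quantities that vanish as $(\theta,\eps)\to(0,0)$, uniformly in $y$, $K$, and $D$.

\emph{Step 1: Lipschitz truncation.} Let $N$ be given by Lemma~\ref{l:cov} with $s=2\theta$ and with $\beta=\beta(n,\lambda)$ to be chosen. Let $A$ be the set of $x$ with $\int_{B_r(x)}h^2>r^n$ for some $r$. By the maximal inequality, $|A|\le C\eps^2$. We claim that $y$ is $C$-Lipschitz on $G:=D\setminus(N\cup A)$.

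For $x\in G$ and $r\le4\lambda$, the convex set $D_r(x):=D\cap B_r(x)$ has measure at least $cr^n$. By~\eqref{e:seg1} and~\eqref{e:seg2}, the pairs $p,q\in D_r(x)$ with $|y(p)-y(q)|>\Lambda r$ have measure at most $C(\beta+\Lambda^{-1})r^{2n}$. Fixing $\beta$ small and $\Lambda$ large, we find $m_r(x)\in\R^n$ with
\[
|\{q\in D_r(x):|y(q)-m_r(x)|>Cr\}|<\tfrac c2(r/2)^n\,.
\]
It follows that $|m_r(x)-m_{r/2}(x)|\le Cr$. Since $y$ is continuous at $x$, we get $|m_r(x)-y(x)|\le Cr$. If $x,z\in G$ and $r=2|x-z|$, then $D_{r/2}(x)\subset D_r(x)\cap D_r(z)$, so that $|m_r(x)-m_r(z)|\le Cr$. The claim follows.

Let $f\colon\R^n\to\R^n$ be a $C$-Lipschitz extension of $y|_G$, and set $h_f:=\dd(\nabla f)$. Then
\begin{equation}\label{e:hf}
|D\setminus G|=o(1)\,,\qquad\int_{D\setminus N}h_f^2\le C\eps^2\,,\qquad\int_Dh_f^2=o(1)\,.
\end{equation}
By (R1) and the Lipschitz bound, after composing $y$ and $f$ with a rigid motion we have $\tau:=\max_{\overline D}|f-\mathrm{id}|=o(1)$. The set $D':=\{z\in D:\dist(z,\partial D)>\tau\}$ is convex, $|D\setminus D'|=o(1)$, and $\deg(f,D,z)=1$ for $z\in D'$.

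\emph{Step 2: a generalized inverse.} For a.e.\ $z\in D'$ define
\[
w(z):=\sum_{x\in D\cap f^{-1}(z)}x\,\sgn\det\nabla f(x)\,.
\]
Let $\varphi\in C_c^\infty(D')$ and $|\xi|=1$. The function $\varphi\circ f$ vanishes near $\partial D$, and Piola's identity gives $\operatorname{div}(\varphi(f)\adj\nabla f\,\xi)=\partial_\xi\varphi(f)\det\nabla f$. By the area and degree formulas, $w\in L^1(D')$ and
\begin{equation}\label{e:inv}
\int_{D'}w\,\partial_\xi\varphi\,\di z=-\int_D\varphi(f)\adj\nabla f\,\xi\,\di x\,,\qquad\int_D\varphi(f)\det\nabla f\,\di x=\int_{D'}\varphi\,\di z\,.
\end{equation}
On bounded sets of matrices,
\begin{equation}\label{e:adj}
|\adj F\,\xi|\le\det F+C\dd(F)\,,
\end{equation}
because $|\adj F\,\xi|$ and $\det F$ are locally Lipschitz and equal $1$ on $SO(n)$.

Let $O:=D'\setminus f(\overline N)$, an open set, and let $\varphi_t$ be a mollifier supported in $\overline B_t(0)$. If $\overline B_t(z)\subset O$, then~\eqref{e:inv} and~\eqref{e:adj} give
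\[
|\partial_\xi(w*\varphi_t)(z)|\le1+g_t(z)\,,\qquad g_t(z):=C\int_{D\setminus N}\varphi_t(z-f(x))\,h_f(x)\,\di x\,.
\]
By~\eqref{e:hf}, $\int g_t\le C\eps$. Integrating along segments, and using~\eqref{e:seg1} and Fatou's lemma as $t\to0$, we obtain
\begin{equation}\label{e:back}
\iint_{\{[z,\tilde z]\subset O\}}\big(|w(z)-w(\tilde z)|-|z-\tilde z|\big)^+\di z\,\di\tilde z\le C\eps\,.
\end{equation}
The set $f(\overline N)$ is covered by balls with $\sum r_i^{n-1}\le C\theta$. By~\eqref{e:seg2}, the pairs in $D'\times D'$ missing from~\eqref{e:back} have measure $o(1)$.

Let $S$ be the set of $z\in D'$ having exactly one preimage in $D$, at which $\det\nabla f>0$. Since the degree is $1$,
\[
|D'\setminus S|\le\int_{D'}\big(\#(D\cap f^{-1}(z))-1\big)\,\di z\le\int_D\big(|\det\nabla f|-\det\nabla f\big)\le C\int_Dh_f=o(1)\,.
\]
Let $D_0:=\{x\in D\cap f^{-1}(S):\det\nabla f(x)\ge\frac12\}$. We have $|S|=\int_{D\cap f^{-1}(S)}\det\nabla f\le|D_0|+C\int_Dh_f$, and so $|D\setminus D_0|=o(1)$. On $D_0$ we have $w\circ f=\mathrm{id}$, and $|D_0\cap f^{-1}(E)|\le2|E|$ for every measurable $E$.

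\emph{Step 3: distances are almost preserved.} By Step 2, for every $\Lambda\ge1$ the inequality $|p-q|\le|f(p)-f(q)|+\Lambda\eps$ holds for all $(p,q)\in D\times D$ outside a set of measure $C/\Lambda+o(1)$. In the other direction, $|f(p)-f(q)|\le|p-q|+\int_{[p,q]}h_f$ for a.e.\ pair, and the pairs whose segment meets $N$ have measure $o(1)$. Given $\eta>0$, we can therefore choose $\Lambda$ large, and then $\theta$ and $\eps_0$ small, so that the symmetric set
\[
\mathcal B:=\big\{(p,q)\in D\times D:\big||f(p)-f(q)|-|p-q|\big|>\Lambda\eps\big\}
\]
has measure at most $\eta$.

Let $c(n)$ be a small radius. If $\eta$ is small, Fubini's theorem provides $p_0\in B_{c(n)}(x_0)$ and $p_i\in B_{c(n)}(x_0+e_i/2)$, $i=1,\dots,n$, such that $(p_i,p_j)\notin\mathcal B$ and each section $\mathcal B_i:=\{x:(p_i,x)\in\mathcal B\}$ has measure at most $\sqrt\eta$. Define $F\in\M^n$ by $F(p_i-p_0)=f(p_i)-f(p_0)$. Then $|F-\Id|\le C\tau$, so that $\det F>0$. By polarization, for $x\in D\setminus\bigcup_i\mathcal B_i$,
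\[
|F^TF-\Id|\le C\Lambda\eps\,,\qquad\big|F^T(f(x)-f(p_0))-(x-p_0)\big|\le C\Lambda\eps\,.
\]
The rotation $R$ in the polar decomposition of $F$ satisfies $|F-R|\le C\Lambda\eps$. Hence $|f(x)-f(p_0)-R(x-p_0)|\le C\Lambda\eps$ for these $x$. Since $f=y$ on $G$, it suffices to require $(n+1)\sqrt\eta+|D\setminus G|\le\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rig}]
Assume first that $y\in W^{2,\infty}(U\setminus K;\R^n)$ with $K\subset\overline U$ compact, and let $s>\HH^{n-1}(K)$. Take $N$ from Lemma~\ref{l:cov}, with $\beta=\beta(U)$ to be chosen, and set $Z:=U\cap N$. Intersecting a ball with a convex set does not increase its perimeter, so $P(Z)\le Cs$. We may assume that $F:=\overline U\setminus N$ is not empty.

Choose points $x_i\in\overline U\setminus F$ such that, with $r_i:=\dist(x_i,F)/10$, the balls $B_{r_i/5}(x_i)$ are disjoint and the balls $B_{r_i}(x_i)$ cover $\overline U\setminus F$. Then the balls $B_{8r_i}(x_i)$ have bounded overlap. Let $\varphi_i$ be a partition of unity on $\overline U\setminus F$, with $\varphi_i$ supported in $B_{2r_i}(x_i)$ and $C/r_i$-Lipschitz. Write $i\sim j$ if $B_{2r_i}(x_i)$ meets $B_{2r_j}(x_j)$. In that case $\frac23r_i\le r_j\le\frac32r_i$ and $B_{2r_j}(x_j)\subset B_{8r_i}(x_i)$.

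The convex set $D_i:=U\cap B_{8r_i}(x_i)$ contains a ball of radius $cr_i$, and $|D_i\cap D_j|\ge cr_i^n$ if $i\sim j$. Since $\overline{D_i}$ lies in a ball of radius $19r_i$ centred in $F$, we have $\HH^{n-1}(K\cap\overline{D_i})\le\beta(19r_i)^{n-1}$. Let $\eps_i:=\|\dd(\nabla y)\|_{L^2(D_i)}$. We fix $\sigma$ small and then $\beta$ small, and apply Proposition~\ref{p:poin} to a rescaling of $D_i$. This gives rigid motions $a_i$ with
\begin{equation}\label{e:ai}
|y-a_i|\le Cr_i^{1-n/2}\eps_i
\end{equation}
on all of $D_i$ except for a set which occupies at most a quarter of each $D_i\cap D_j$, $j\sim i$. By~\eqref{e:aff},
\begin{equation}\label{e:aij}
\|a_i-a_j\|_{L^\infty(D_i)}+r_i|\nabla a_i-\nabla a_j|\le Cr_i^{1-n/2}(\eps_i+\eps_j)\qquad\text{for }i\sim j\,.
\end{equation}

Define $\hat y:=y+\sum_i\varphi_i(a_i-y)$, so that $\hat y=y$ in $U\setminus Z$ and $\hat y=\sum_i\varphi_ia_i$ in $Z$. We check that $\hat y$ is Lipschitz. Since $\dist(K,F)>0$, the set $\mathcal J$ of indices for which $\overline B_{8r_i}(x_i)$ meets $K$ is finite. The function $1-\sum_{i\in\mathcal J}\varphi_i$ vanishes near $K$, so $y+\sum_{i\in\mathcal J}\varphi_i(a_i-y)$ is Lipschitz. For $i\notin\mathcal J$, the map $y$ is Lipschitz on $D_i$ and~\eqref{e:ai} gives $|y-a_i|\le C_yr_i$ on $D_i$, where $C_y$ depends on $\|\nabla y\|_\infty$. The remaining terms are thus uniformly Lipschitz and have bounded overlap.

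On $U\cap B_{r_i}(x_i)$ we have $\hat y-a_i=\sum_{j\sim i}\varphi_j(a_j-a_i)$. Therefore~\eqref{e:aij} yields
\[
\int_Z\dd^2(\nabla\hat y)\le\sum_i\int_{U\cap B_{r_i}(x_i)}|\nabla\hat y-\nabla a_i|^2\le C\sum_i\eps_i^2\le C\int_U\dd^2(\nabla y)\,.
\]
Applying (R1) to $\hat y$ gives the required estimate on $U\setminus Z$.

For a general $y$, take $y_k$ and $K_k$ from (R2), and let $Z_k$ and $a_k$ correspond to $s=\HH^{n-1}(K_k)+1/k$. Along a subsequence, $\one_{Z_k}\to\one_Z$ in $L^1$ with $P(Z)\le C\HH^{n-1}(J_y)$. If $|U\setminus Z|=0$ there is nothing to prove. Otherwise the $a_k$ are bounded by~\eqref{e:aff}, and we conclude by Fatou's lemma.
\end{proof}

We turn to Theorem~\ref{t:sep}. A sequence $(y_k,a_k,\eps_k)$ as in its statement is called \emph{admissible}, and a set $E$ satisfying~\eqref{e:att} is said to be \emph{attached} to $a_k$. We associate with the sequence the measures
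\[
m_k:=\HH^{n-1}\res J_{y_k}+\eps_k^{-2}\dd^2(\nabla y_k)\,\di x\,.
\]
Increasing $\eps_k$ decreases $m_k$. To \emph{rescale} a cube $x_0+rSQ$, $S\in SO(n)$, means to replace $y_k$ by $r^{-1}y_k(x_0+rS\,\cdot)$, to do the same for the rigid motions, and to replace $\eps_k$ by $r^{-1/2}\eps_k$. This multiplies the masses $m_k$ by $r^{1-n}$ and the quotient in~\eqref{e:att} by $r^{-1/2}$.

Let $Q^\pm:=Q\cap\{\pm x_n>0\}$. We define $\gamma$ as the infimum of $\liminf_km_k(Q)$ over all admissible sequences in $Q$ for which $Q^-$ is attached to $a_k$.

\begin{proposition}\label{p:att}
We have $\gamma>0$. If an admissible sequence in $U$ satisfies $m_k\overset*\rightharpoonup\mu$, then along a subsequence there is an attached set $E$. It has finite perimeter in $U$, and $\gamma|D\one_E|\le\mu$.
\end{proposition}

\begin{proof}
Let $g_k:=|y_k-a_k|/\eps_k$. We may assume that $\one_{\{g_k>M\}}\overset*\rightharpoonup\pi_M$ in $L^\infty(U)$ for every $M\in\mathbb N$. Set $\pi:=\inf_M\pi_M$. In a ball $B\Subset U$ of radius $r$, Theorem~\ref{t:rig} gives rigid motions $b_k$ and sets $Z_k$ such that $(y_k-b_k)/\eps_k$ is bounded in $L^2(B\setminus Z_k)$ and $|Z_k|\le Cm_k(B)^{n/(n-1)}$. Along a subsequence, $|a_k-b_k|/\eps_k$ is either bounded on $B$ or tends to $+\infty$ in measure. Accordingly,
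\begin{equation}\label{e:pi}
\min\Big\{\int_B\pi\,,\ \int_B(1-\pi)\Big\}\le C\min\big\{r^n,\mu(\overline B)^{\frac n{n-1}}\big\}\le Cr\mu(\overline B)\,,
\end{equation}
with $C=C(n)$. For a.e.\ $x$ we have $\mu(\overline B_r(x))=O(r^n)$, and hence $\pi(x)\in\{0,1\}$. Thus $E:=\{\pi=0\}$ is attached to $a_k$. For a standard mollifier $\varphi_r$, \eqref{e:pi} gives $|\nabla(\one_E*\varphi_r)(x)|\le Cr^{-n}\mu(\overline B_r(x))$. Therefore $|D\one_E|\le C\mu$. In particular $\gamma\ge1/C$.

Let $\vartheta$ be the density of $\mu$ with respect to $\HH^{n-1}\res\partial^*E$. For $\HH^{n-1}$-a.e.\ $x_0\in\partial^*E$, consider the cubes $Q_r:=x_0+rSQ$, where $Se_n$ is the outer normal to $E$. As $r\to0$, we have $r^{1-n}\mu(\overline{Q_r})\to\vartheta(x_0)$, and the rescalings of $E$ converge to $Q^-$. Take $r_j\to0$. We can choose $M_j\ge1$ and then $k=k_j$ such that
\[
|\{g_k>M_j\}\cap E|+|\{g_k\le jM_j\}\setminus E|\le r_j^n/j\,,\qquad m_k(Q_{r_j})\le\mu(\overline{Q_{r_j}})+r_j^{n-1}/j\,.
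\]
Rescale $Q_{r_j}$, and increase the parameter $r_j^{-1/2}\eps_{k_j}$ to $M_j\eps_{k_j}/r_j$. We obtain an admissible sequence in $Q$ with attached set $Q^-$ and masses at most $\vartheta(x_0)+o(1)$. Hence $\vartheta(x_0)\ge\gamma$.
\end{proof}

It remains to show that $\gamma\ge1$. For a cube $Q'$ parallel to $Q$, with side $\ell$ and centre $z$, we introduce the slabs $S^\pm(Q'):=Q'\cap\{\pm(x_n-z_n)>\ell/8\}$. The next lemma is a form of the classical local minimality of flat interfaces.

\begin{lemma}\label{l:flat}
There is $\sigma_0\in(0,\frac18)$ such that, if $E\subset Q$ satisfies $P(E;Q)\le1$, $|S^-(Q)\setminus E|\le\sigma_0$, and $|S^+(Q)\cap E|\le\sigma_0$, then $E=Q\cap\{x_n<t\}$ up to a null set, for some $|t|\le\frac14$.
\end{lemma}

\begin{proof}
For $t\in(\frac18,\frac14)$ let $V_-(t):=|(Q\setminus E)\cap\{x_n<-t\}|$ and $V_+(t):=|E\cap\{x_n>t\}|$. By the relative isoperimetric inequality, $P(E;Q\cap\{\pm x_n>t\})\ge cV_\pm(t)^{\frac{n-1}n}$. If $\sigma_0$ is small, then $|V_\pm'|\le\frac c2V_\pm^{\frac{n-1}n}$ on a set of positive measure. Otherwise $V_\pm^{1/n}$ would decrease with slope at least $c/(2n)$, contradicting $0\le V_\pm\le\sigma_0$. Pick generic points $t_\pm$ in these sets, and let $Q_m:=Q\cap\{-t_-<x_n<t_+\}$. Comparing the sections of $E$ at the heights $-t_-$ and $t_+$, we get $|D_n\one_E|(Q_m)\ge1-|V_-'(t_-)|-|V_+'(t_+)|$. Hence
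\[
1\ge P(E;Q)\ge1+\tfrac c2\big(V_-(t_-)^{\frac{n-1}n}+V_+(t_+)^{\frac{n-1}n}\big)+\big(|D\one_E|-|D_n\one_E|\big)(Q_m)\,.
\]
So $V_\pm(t_\pm)=0$ and $\one_E$ depends only on $x_n$. Since $P(E;Q)\le1$, it has a single jump, at a height $t$ with $|t|\le\frac18+\sigma_0$.
\end{proof}

\begin{proposition}\label{p:gamma}
We have $\gamma\ge1$.
\end{proposition}

\begin{proof}
Suppose that $\gamma<1$. Set $\eta:=(1-\gamma)/4$ and $\sigma:=\min\{\sigma_0,\eta/6\}$.

\emph{Step 1: an optimal sequence.} By a diagonal argument as in the proof of Proposition~\ref{p:att}, there is an admissible sequence with attached set $Q^-$ and $m_k(Q)\to\gamma$. By the same proposition, $m_k\overset*\rightharpoonup\gamma\HH^{n-1}\res(Q\cap\{x_n=0\})$. Theorem~\ref{t:rig} in a ball $B\Subset Q^+$ gives rigid motions $b_k$ with $(y_k-b_k)/\eps_k\to0$ in measure on $B$. The set attached to $b_k$ contains $B$ and has no perimeter in $Q^+$, so it contains $Q^+$. It follows that $\|b_k-a_k\|_{L^\infty(Q)}/\eps_k\to\infty$.

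Along a subsequence, $(b_k-a_k)/\|b_k-a_k\|_{L^\infty(Q)}$ converges to a nonzero affine map. The two largest singular values of a difference of rotations coincide, so the gradient of this map does not have rank one. Hence the map does not vanish identically on $\{x_n=0\}$, and it has no zeros on some closed cube in $Q$ centred on that plane. Let $\Delta_k$ be the minimum of $|b_k-a_k|$ on this cube, so that $\Delta_k/\eps_k\to\infty$. We increase $\eps_k$ to $(\eps_k\Delta_k)^{1/2}$ and rescale the cube. After renaming, we have maps $y_k$ on $Q$ and rigid motions $a_k^\pm$ such that
\[
\limsup_km_k(Q)\le\gamma\,,\qquad\frac{y_k-a_k^\pm}{\eps_k}\to0\text{ in measure on }Q^\pm\,,\qquad\frac{\Delta_k}{\eps_k}\to\infty\,,
\]
where now $\Delta_k:=\inf_Q|a_k^+-a_k^-|$. Put $T_k:=(\Delta_k/\eps_k)^{1/2}$.

\emph{Step 2: passing to half the scale.} For fixed $k$, a \emph{marked cube} is a cube $Q'\subset Q$ parallel to $Q$, of side $\ell$, together with rigid motions $a^\pm$ such that
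\begin{equation}\label{e:mark}
m_k(Q')\le\ell^{n-1}m_k(Q)\,,\qquad\big|\{x\in S^\pm(Q'):|y_k-a^\pm|>\eps_k\ell^{1/2}\}\big|\le\sigma\ell^n\,.
\end{equation}
A \emph{successor} is a marked cube $(Q'',b^\pm)$ of side $\ell/2$, with $Q''\subset Q'$ and $|b^\pm-a^\pm|\le T_k\eps_k\ell^{1/2}$ on $Q''$. We claim that, for large $k$, every marked cube with $|a^+-a^-|\ge\Delta_k/2$ on $Q'$ has a successor.

If not, take a sequence of counterexamples and rescale them to $Q$. We indicate the rescaled objects by a hat. Along a subsequence, $\hat m_k\overset*\rightharpoonup\mu$ and there are sets $E^\pm$ attached to $\hat a_k^\pm$. By~\eqref{e:mark}, $\limsup_k\hat m_k(Q)\le\gamma$ and $|S^\pm(Q)\setminus E^\pm|\le\sigma$. The sets $E^\pm$ are disjoint, because $\inf_Q|\hat a_k^+-\hat a_k^-|/\hat\eps_k\to\infty$. Proposition~\ref{p:att} gives $P(E^\pm;Q)\le1$. Lemma~\ref{l:flat} therefore applies to $E^-$ and to $Q\setminus E^+$. Since $\mu\ge\gamma|D\one_{E^\pm}|$ and $\mu(Q)\le\gamma$, the two interfaces coincide. So there is $|t|\le\frac14$ with
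\[
E^\pm=Q\cap\{\pm(x_n-t)>0\}\,,\qquad\mu=\gamma\HH^{n-1}\res(Q\cap\{x_n=t\})\,.
\]
As $\mu(Q)=\gamma$, we have $\hat m_k(Q\cap\{|x_n-t|\ge\frac1{16}\})\to0$.

There are $2^{n-1}$ disjoint cubes of side $\frac12$ in $Q$ whose centres are at height $t$. Along a subsequence, one of them, $Q''$, satisfies $\hat m_k(Q'')\le2^{1-n}\hat m_k(Q)$. Moreover $\hat m_k(S^\pm(Q''))\to0$. By Theorem~\ref{t:rig} there are rigid motions $b_k^\pm$ with $(\hat y_k-b_k^\pm)/\hat\eps_k\to0$ in measure on $S^\pm(Q'')$. Since $S^\pm(Q'')\subset E^\pm$, the affine maps $(b_k^\pm-\hat a_k^\pm)/\hat\eps_k$ are bounded. Since $T_k\to\infty$, scaling back produces a successor for large $k$. This contradiction proves the claim.

\emph{Step 3: conclusion.} Fix $k$ so large that the claim holds, $(Q,a_k^\pm)$ is marked, $m_k(Q)\le1-2\eta$, and $7T_k\eps_k\le\Delta_k/2$. Since $2\sum_{j\ge0}2^{-j/2}<7$, we can take successors indefinitely. We obtain marked cubes $(Q',a^\pm)$ of arbitrarily small side $\ell$ with $|a^+-a^-|\ge\Delta_k/2$ on $Q'$.

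Consider the vertical segments crossing such a cube. Those meeting $J_{y_k}$ form a fraction at most $1-2\eta$. Those on which $|y_k-a^+|>\eps_k\ell^{1/2}$ a.e.\ in $S^+(Q')$ form a fraction at most $3\sigma$, and the same holds for $a^-$ and $S^-(Q')$. A fraction at least $\eta$ remains. Since $\int_{Q'}\dd^2(\nabla y_k)\le\eps_k^2\ell^{n-1}$, on one of the remaining segments $y_k$ is absolutely continuous and $\int\dd^2(\nabla y_k)\,\di\HH^1\le\eps_k^2/\eta$. The variation of $y_k$ on this segment is at most $\ell+\eps_k(\ell/\eta)^{1/2}$. Hence
\[
\Delta_k/2\le2\ell+\eps_k(\ell/\eta)^{1/2}+2\eps_k\ell^{1/2}\,,
\]
which is false for small $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sep}]
Pass to a subsequence that realizes the $\liminf$ and has an attached set $E$. If $T_k\to\infty$ slowly enough, $E$ is also attached for the sequence $(y_k,a_k,T_k\eps_k)$. The measures associated with the latter have mass $\HH^{n-1}(J_{y_k})+o(1)$. Propositions~\ref{p:att} and~\ref{p:gamma} give the conclusion.
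\end{proof}

For plates we use Theorem~\ref{t:sep} in the following form: a bar whose crack is smaller than its cross section behaves as if it were unbroken.

\begin{corollary}\label{c:bar}
Let $\delta\in(0,1)$, let $L\ge2$ be an integer, and let $q^\pm$ be the unit cubes at the two ends of $\Pi:=(0,L)\times(0,1)^{n-1}$. Let $y\in GSBV^2(\Pi;\R^n)$ with $\HH^{n-1}(J_y)\le1-\delta$. If $t\ge0$ and $a^\pm$ are rigid motions with $|\{x\in q^\pm:|y-a^\pm|>t\}|\le\delta/4$, then
\[
\|a^+-a^-\|_{L^\infty(\Pi)}\le C(n,\delta,L)\big(t+\|\dd(\nabla y)\|_{L^2(\Pi)}\big)\,.
\]
\end{corollary}

\begin{proof}
Otherwise there are such $y_k$, $a_k^\pm$, $t_k$, and positive numbers $\eps_k\ge t_k+\|\dd(\nabla y_k)\|_{L^2}$, with $|a_k^+-a_k^-|/\eps_k\to\infty$ in measure. The set $E$ attached to $a_k^-$ satisfies $|q^-\setminus E|\le\delta/4$ and $|q^+\cap E|\le\delta/4$. Thus $P(E;\Pi)\ge|E\cap q^-|-|E\cap q^+|\ge1-\delta/2$, which contradicts Theorem~\ref{t:sep}.
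\end{proof}

\section{Proofs of Theorems~\ref{t:small} and~\ref{t:bend}}

We treat the two theorems together as far as possible. Let $\rho\to0$ along a sequence, let $\mathcal G_\rho(y_\rho)\le C$, and let $Y=Y_\rho$ and $u_\rho$ be the corresponding deformations and displacements. We assume one of the following:
\begin{itemize}
\item[(S)] $\eps/\rho^2\to\kappa$ and $u_\rho$ is bounded in measure;
\item[(K)] $\eps=\rho$ and $y_\rho$ is bounded in measure.
\end{itemize}

Fix an orthonormal basis of $\R^{n-1}$ and the associated grid of cubes $q'$ of side $\rho$. For $q'\subset\om$, the \emph{cell} $q:=q'\times\rho I$ is a cube, whose centre we call $X_q$. A \emph{bar} is the interior of the union of consecutive closed cells in a row. Put $W_q:=\int_q\dd^2(\nabla Y)$ and $j_q:=\HH^{n-1}(J_Y\cap q)$, so that $\sum_qW_q\le C\eps^2\rho$ and $\sum_qj_q\le C\rho$. Theorem~\ref{t:rig} gives $a_q(X)=p_q+R_q(X-X_q)$ and $Z_q\subset q$ with
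\begin{equation}\label{e:cell}
\int_{q\setminus Z_q}\rho^{-2}|Y-a_q|^2+|\nabla Y-R_q|^2\le CW_q\,,\qquad P(Z_q)\le Cj_q\,,\qquad|Z_q|\le C\rho j_q\,.
\end{equation}
We define
\[
A_q:=\frac\rho\eps(R_q-\Id)\,,\qquad w_q:=\frac1\eps(p_q-X_q)'\,,\qquad v_q:=\frac\rho\eps(p_q-X_q)_n\,.
\]

For $\delta\in(0,1)$, a cell is \emph{$\delta$-good} if $j_q\le\theta_\delta\rho^{n-1}$, where $\theta_\delta\le\frac12$ is so small that $|Z_q|\le\delta\rho^n/8$. At most $C_\delta\rho^{2-n}$ cells are not $\delta$-good. Suppose that $q$ and $\tilde q$ are $\delta$-good and are the ends of a bar $\Pi$ of at most $L$ cells with $\HH^{n-1}(J_Y\cap\Pi)\le(1-\delta)\rho^{n-1}$. By~\eqref{e:cell}, Chebyshev's inequality, and Corollary~\ref{c:bar},
\begin{equation}\label{e:step}
|R_q-R_{\tilde q}|+\rho^{-1}|a_q(X_{\tilde q})-p_{\tilde q}|\le C_{\delta,L}\Big(\rho^{-n}\int_\Pi\dd^2(\nabla Y)\Big)^{1/2}.
\end{equation}

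We call $q'$ and $q$ \emph{regular} if the block of $3^{n-1}$ cubes around $q'$ lies in $\om$ and the part of $J_Y$ over this block has measure at most $\theta_{1/2}\rho^{n-1}$. All but $C\rho^{2-n}$ of the cubes meeting $\om$ are regular. By~\eqref{e:step}, summing over regular cells with a common face,
\begin{equation}\label{e:disc}
\sum\rho^{n-3}|A_q-A_{\tilde q}|^2\le C\,,\qquad\text{and hence}\qquad\sum\rho^{n-2}|A_q-A_{\tilde q}|\le C\,.
\end{equation}
Let $p_\rho,R_\rho,A_\rho,w_\rho,v_\rho$ be the functions on $\om$ that take the above values on the regular cubes. Elsewhere we set $R_\rho=\Id$ and the others equal to zero. Let $H_\rho$ be the set of $x\in\Om$ such that $(x',\rho x_n)\in q\setminus Z_q$ for a regular $q$. On $H_\rho$ let $\zeta_\rho(x):=((x',\rho x_n)-X_q)/\rho\in[-\frac12,\frac12]^n$, in the coordinates of the grid, and define $\zeta_\rho$ by the same formula over all cubes. With $G_\rho:=\eps^{-1}\one_{H_\rho}(R_\rho^T\nabla_\rho y_\rho-\Id)$, the estimates~\eqref{e:cell} give
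\begin{gather}
|\Om\setminus H_\rho|\le C\rho\,,\qquad\int_{\Om\cap\partial^*H_\rho}\phi_\rho(\nu)\,\di\HH^{n-1}\le C\,,\label{e:H}\\
\|G_\rho\|_{L^2(\Om)}\le C\,,\qquad\|y_\rho-p_\rho-\rho R_\rho\zeta_\rho\|_{L^2(H_\rho)}\le C\rho\eps\,.\label{e:G}
\end{gather}
Along a subsequence, $G_\rho\rightharpoonup G$ in $L^2$. On $H_\rho$ we have $W(\nabla_\rho y_\rho)=W(\Id+\eps G_\rho)$. The sets $H_\rho\cap\{|G_\rho|\le\eps^{-1/2}\}$ fill $\Om$ in the limit. A Taylor expansion on these sets and convexity yield
\begin{equation}\label{e:bulk}
\liminf_{\rho\to0}\frac1{\eps^2}\int_\Om W(\nabla_\rho y_\rho)\ge\frac12\int_\Om\C G\cdot G\ge\frac12\int_\Om\C_0G''\cdot G''\,.
\end{equation}

The next proposition identifies the limits of the cell quantities.

\begin{proposition}\label{p:cells}
In case \emph{(K)}, a subsequence of $y_\rho$ converges in measure. If $y_\rho\to y$ in measure, then $y(x)=r(x')$ with $r\in\mathcal K(\om)$, and for every grid
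\[
\Phi_\rho:=(p_\rho,R_\rho)\to\Phi:=(r,F_r)\qquad\text{in measure}.
\]
In case \emph{(S)}, $A_\rho$ is bounded in measure. If $u_\rho\to u$ in measure, then $u$ has the form~\eqref{e:KL} with $\psi\in GSBV^2(\om;\R^{n-1})$, and for every grid
\[
\Phi_\rho:=(w_\rho,v_\rho,A_\rho)\to\Phi:=(\overline u,v,A)\qquad\text{in measure},\qquad A:=e_n\otimes\psi-\psi\otimes e_n\,.
\]
\end{proposition}

\begin{proof}
On each cube of the dual grid whose vertices are all centres of regular cubes, let $\tilde A_\rho$ be the multilinear interpolation of the values $A_q$. Set $\tilde A_\rho=0$ elsewhere. By~\eqref{e:disc}, $\|\nabla\tilde A_\rho\|_{L^2}+\HH^{n-2}(J_{\tilde A_\rho})\le C$ and $\tilde A_\rho-A_\rho\to0$ in measure. By (R3), if $A_\rho$ is bounded in measure, then a subsequence converges in measure to an element of $GSBV^2(\om;\M^n)$.

In case (K), this shows that $R_\rho\to F\in GSBV^2$ along a subsequence, with $F\in SO(n)$ a.e. Also (R3) applies to $y_\rho$, so that $y_\rho\to y$ and $\nabla'y_\rho\rightharpoonup\nabla'y$. By~\eqref{e:G}, $y_\rho-p_\rho\to0$ and $\nabla_\rho y_\rho-R_\rho\to0$ in measure. Hence $y=r(x')$ and $F=F_r$.

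In case (S), \eqref{e:G} gives
\begin{equation}\label{e:exp}
u_\rho'=w_\rho+(A_\rho\zeta_\rho)'+o(1)\,,\qquad(u_\rho)_n=v_\rho+\rho(A_\rho\zeta_\rho)_n+o(1)
\end{equation}
in measure. We apply~\eqref{e:aff} on the cells where $w_\rho+(A_\rho\zeta_\rho)'$ is bounded by $M$ on half of the volume. It follows that the first $n-1$ rows of $A_\rho$ are bounded in measure. The last row of a rotation is a polynomial in the other rows, so $A_\rho$ is bounded in measure. Along a subsequence $A_\rho\to A\in GSBV^2$. The limit is skew, because
\begin{equation}\label{e:skew}
\sym A_\rho=-\frac\eps{2\rho}A_\rho^TA_\rho\,.
\end{equation}
Now let $u_\rho\to u$, and let $\xi$ be a direction of the grid. Then $u_\rho'(\cdot+\rho\xi/2)-u_\rho'\to0$ locally in measure. By~\eqref{e:exp}, on half of each cell this difference is $\frac12(A_\rho\xi)'+o(1)$. So $A''=0$, that is, $A=e_n\otimes\psi-\psi\otimes e_n$ for some $\psi$. Then~\eqref{e:exp} gives $w_\rho\to u'+x_n\psi$ and $v_\rho\to u_n$, and these limits do not depend on $x_n$.

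In both cases $\Phi$ is determined by $y$ or $u$, so it depends neither on the grid nor on the subsequence.
\end{proof}

We can now prove the lower bound for the surface energy.

\begin{proposition}\label{p:surf}
If $y_\rho$ converges in measure in case \emph{(K)}, or $u_\rho$ does in case \emph{(S)}, then
\[
\HH^{n-2}(J_\Phi)\le\liminf_{\rho\to0}\int_{J_{y_\rho}}\phi_\rho(\nu_{y_\rho})\,\di\HH^{n-1}\,.
\]
\end{proposition}

\begin{proof}
For a unit vector $\xi\in\R^{n-1}$ we use a grid having $\xi$ as one of its directions. In case (S), let $\Phi_\rho^\xi$ and $\Phi^\xi$ be obtained by replacing $w_\rho$ and $\overline u$ with $w_\rho\cdot\xi$ and $\overline u\cdot\xi$. In case (K), let $\Phi^\xi_\rho:=\Phi_\rho$ and $\Phi^\xi:=\Phi$.

\emph{Step 1: unbroken bars.} Fix $\delta,g,M>0$. Let $\Pi$ be a bar with direction $\xi$ and length $l\le1$, whose end cells are regular and $\delta$-good. Assume that $|\Phi_\rho^\xi|\le M$ on the first cell and
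\begin{equation}\label{e:unb}
\HH^{n-1}(J_Y\cap\Pi)\le(1-\delta)\rho^{n-1}\,,\qquad\int_\Pi\dd^2(\nabla Y)\le g\,\eps^2\rho^{n-1}\,.
\end{equation}
We claim that the values of $\Phi_\rho^\xi$ on the end cells differ by at most $C_*l^{1/2}$, where $C_*$ depends on $\delta,g,M$ but not on $\rho$ or $l$.

At most $1/\theta_\delta$ cells of $\Pi$ are not $\delta$-good. Let $q_1,\dots,q_m$ be the $\delta$-good ones, in order, and write $X_{q_{i+1}}-X_{q_i}=l_i\xi$. Estimate~\eqref{e:step} applies to consecutive pairs, with $L\le2+1/\theta_\delta$. Since $m\le l/\rho$, summing and using the Cauchy-Schwarz inequality we find
\[
\max_i|A_{q_i}-A_{q_1}|\le Cl^{1/2}\,,\qquad\Big|p_{q_m}-p_{q_1}-\sum_{i<m}l_iR_{q_i}\xi\Big|\le C\eps l^{1/2}\,.
\]
This proves the claim in case (K). In case (S) all $A_{q_i}$ are bounded. So $|R_{q_i}\xi\cdot e_n|\le C\eps/\rho$ and, by~\eqref{e:skew}, $|(R_{q_i}\xi-\xi)\cdot\xi|\le C\eps^2/\rho^2\le C\eps$. Thus $v_\rho$ and $w_\rho\cdot\xi$ change by at most $C(l+l^{1/2})$, and the claim follows.

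\emph{Step 2: blow-up.} Let $\mu_\rho$ and $\lambda_\rho$ be the projections on $\om$ of the measures $\rho^{-1}\HH^{n-1}\res J_Y$ and $\rho^{-1}\eps^{-2}\dd^2(\nabla Y)\,\di X$. Along a subsequence realizing the $\liminf$, they converge weakly$^*$ to $\mu$ and $\lambda$. By~\cite[Theorem~2.56]{AFP}, for $\HH^{n-2}$-a.e.\ $x_0$ there is $\Lambda>0$ with $\lambda(\overline B_s(x_0))\le\Lambda s^{n-2}$ for small $s$. By the same theorem, it suffices to prove that every such $x_0\in J_\Phi$ satisfies
\begin{equation}\label{e:dens}
\liminf_{s\to0}s^{2-n}\mu(\overline B_s(x_0))\ge\alpha\,,
\end{equation}
where $\alpha$ is the measure of the unit ball of $\R^{n-2}$, and $\alpha=1$ if $n=2$.

Let $\nu$ be the normal at $x_0$ and let $\delta\in(0,\frac14)$. For a unit vector $\xi$ put $\Sigma:=\{z\in\xi^\perp:|z|<1-\delta\}\subset\R^{n-1}$. We choose $\xi$ so close to $\nu$ that the sets $\Sigma\pm(\frac\delta2,\delta)\xi$ lie in $\{\pm x'\cdot\nu>0\}$. We can also require that the one-sided limits $\Phi^{\xi,\pm}$ of $\Phi^\xi$ at $x_0$ be distinct. Set
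\[
h:=|\Phi^{\xi,+}-\Phi^{\xi,-}|\,,\qquad M:=|\Phi^{\xi,-}|+h\,,\qquad g:=2\Lambda/\delta\,.
\]
Take $s$ small, so that in particular $C_*(2s)^{1/2}<h/3$, and then $\rho$ small.

We use the definition of $\Phi^{\xi,\pm}$ and Proposition~\ref{p:cells}. For all $z\in s\Sigma$ outside a set of $\HH^{n-2}$-measure $\delta s^{n-2}$, there are $t^\pm\in(s\delta/2,s\delta)$ such that $x_0+z\pm t^\pm\xi$ belongs to a regular $\delta$-good cell on which $|\Phi_\rho^\xi-\Phi^{\xi,\pm}|<h/3$. The bar joining these two cells lies over $B_s(x_0)$ and has length at most $2s$. Since $\lambda_\rho(B_s(x_0))\le2\Lambda s^{n-2}$, it satisfies the second inequality in~\eqref{e:unb} for all $z$ outside a further set of measure $\delta s^{n-2}$. For the remaining $z$, Step 1 shows that the first inequality in~\eqref{e:unb} fails.

Each row of the grid accounts for a set of $z$ of measure at most $\rho^{n-2}$. Counting rows, we obtain
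\[
\mu_\rho(B_s(x_0))\ge(1-\delta)\big(\alpha(1-\delta)^{n-2}-2\delta\big)s^{n-2}\,.
\]
Letting $\rho\to0$, then $s\to0$, and then $\delta\to0$ gives~\eqref{e:dens}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
\emph{Step 1: compactness.} Assume (S) and fix $M\ge1$. By~\eqref{e:disc} there is $M_\rho\in(M,M+1)$ such that the union $B_\rho$ of the regular cubes with $|A_q|\le M_\rho$ has bounded perimeter in $\om$. Let $\tilde H_\rho:=H_\rho\cap(B_\rho\times I)$ and $\tilde u_\rho:=u_\rho\one_{\tilde H_\rho}$. By~\eqref{e:H}, the integral of $\phi_\rho(\nu)$ over $J_{\tilde u_\rho}$ is bounded. By~\eqref{e:skew},
\begin{equation}\label{e:strain}
e^\rho(\tilde u_\rho)=\one_{\tilde H_\rho}\Big(\sym(R_\rho G_\rho)-\frac\eps{2\rho^2}A_\rho^TA_\rho\Big)\,,
\end{equation}
which is bounded in $L^2$. By (R3), $\tilde u_\rho$ is relatively compact in measure. Since $A_\rho$ is bounded in measure, $\limsup_\rho|\Om\setminus\tilde H_\rho|\to0$ as $M\to\infty$. Hence $u_\rho$ is relatively compact as well.

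\emph{Step 2: lower bound.} Let $u_\rho\to u$ in measure with bounded energy, and let $\overline u,v,\psi,A$ be as in Proposition~\ref{p:cells}. Along a subsequence, $\one_{B_\rho}\to\one_B$ in $L^1$, with $B\supset\{|A|<M\}$. By (R5), $u\one_{B\times I}\in\KL(\Om)$ and $e(\tilde u_\rho)\rightharpoonup e(u\one_{B\times I})$. By (R6), $\psi=\nabla v$ a.e.\ in $B$. We pass to the limit in the upper left block of~\eqref{e:strain}, using $R_\rho\to\Id$ and $(A^TA)''=\psi\otimes\psi$. Since $M$ is arbitrary, we get
\[
\sym G''=e(u)''+\frac\kappa2\nabla v\otimes\nabla v\qquad\text{a.e.\ in }\Om\,.
\]
Together with~\eqref{e:bulk} and Proposition~\ref{p:surf}, this gives $\E_0^\kappa(u)\le\liminf_\rho\E_\rho(u_\rho)$, once we know that $u\in\KL_*(\Om)$.

Since $\nabla\psi\in L^1$, the coarea formula in $GSBV$ provides $t_j\to\infty$ such that the sets $B_j:=\{|\psi|<t_j\}$ have finite perimeter and
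\begin{equation}\label{e:coarea}
\HH^{n-2}\big((\om\cap\partial^*B_j)\setminus J_\psi\big)\to0\,.
\end{equation}
Each $B_j$ is contained in one of the sets $B$ above, so $u_j:=u\one_{B_j\times I}\in\KL(\Om)$. At a point of $J_\psi$, the set $B_j$ has density one for large $j$. Such a point belongs to $J_{\psi\one_{B_j}}$, hence to $\Gamma_{u_j}$ up to a null set, and hence to $\Gamma_u$. So $J_\psi\subset\Gamma_u$ up to a null set, and $u\in\KL_*(\Om)$.

\emph{Step 3: reduction of the upper bound.} Let $\E_0^\kappa(u)<+\infty$. If $B$ has finite perimeter and $u\one_{B\times I}\in\KL(\Om)$, then
\[
\E_0^\kappa(u\one_{B\times I})\le\E_0^\kappa(u)+\HH^{n-2}\big((\om\cap\partial^*B)\setminus\Gamma_u\big)\,.
\]
The $\Gamma$-$\limsup$ is lower semicontinuous. We may therefore replace $u$ by $u\one_{B\times I}$, whenever $|\om\setminus B|$ and the last term can be made arbitrarily small. We do this three times.

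First, by the definition of $\KL_*(\Om)$, we may assume $u\in\KL(\Om)$.

Second, we may assume $\overline u,\psi\in GSBV^2(\om;\R^{n-1})$. This is automatic if $n=2$. For $n\ge3$ we argue in the manner of~\cite[Section 5]{CCS}. Let $w\in\{\overline u,\psi\}$ and $\eta>0$. Choose $K\subset J_w$ with $\HH^{n-2}(J_w\setminus K)<\eta$, where $K$ is a finite disjoint union of compact subsets of $C^1$ hypersurfaces. At a small enough scale, cover $\om$ with bounded overlap by finitely many cubes missing $K$, boundary cylinders missing $K$, and cubes centred on $K$ and aligned with the tangent plane. Split each of the latter in two along the hypersurface. The resulting domains miss $K$ and have a Lipschitz character independent of $\eta$. Apply (R4) in each of them, and let $Z$ be the union of the exceptional sets. Then $P(Z)\le C\eta$ and $w\one_{\om\setminus Z}\in GSBV^2$.

Third, by~\eqref{e:coarea}, we may assume that $\psi$ is bounded.

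Now $u'\in GSBV^2(\Om;\R^{n-1})$. On a.e.\ line parallel to $e_\alpha+e_n$, both $u_\alpha+v$ and $u_\alpha$ are piecewise $H^1$, with an integrable number of jumps. The same is then true of $v$ on a.e.\ line in $\om$ parallel to $e_\alpha$, where its derivative is $\psi_\alpha$. By the slicing characterization of $SBV$, applied to the truncations of $v$, we get $v\in GSBV^2(\om)$. Thus $u\in GSBV^2(\Om;\R^n)$.

\emph{Step 4: recovery sequence.} For $\chi\in C^\infty(\overline\Om;\R^n)$ set $u_\rho:=u+(\rho\chi',\rho^2\chi_n)$, and let $y_\rho$ be given by~\eqref{e:u}. Then $u_\rho-u\to0$ uniformly, and the surface energy equals $\HH^{n-2}(\Gamma_u)$. Let $A:=e_n\otimes\psi-\psi\otimes e_n$, and let $F$ be $\nabla'u'$ extended by zeros to an $n\times n$ matrix. Then
\[
\nabla_\rho y_\rho=\Id+\frac\eps\rho A+\eps(F+\partial_n\chi\otimes e_n)+O(\eps\rho)\,.
\]
The matrices $R_\rho:=\exp(\frac\eps\rho A)$ are rotations. Since $A$ is bounded,
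\[
G_\rho:=\eps^{-1}(R_\rho^T\nabla_\rho y_\rho-\Id)\to G:=F-\frac\kappa2A^2+\partial_n\chi\otimes e_n\qquad\text{in }L^2\,.
\]
By~\eqref{e:W}, a Taylor expansion, and dominated convergence, the bulk energy tends to $\frac12\int_\Om\C G\cdot G$. We have $\sym G''=\mathrm E_\kappa(u)$, and the fields $\partial_n\chi$ are dense in $L^2(\Om;\R^n)$. So the infimum of this integral over $\chi$ is the bulk term of $\E_0^\kappa(u)$. A diagonal argument completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bend}]
Compactness is contained in Proposition~\ref{p:cells}. Let $y_\rho\to r$ in measure with bounded energy. Since $r,F_r\in GSBV^2$, we have $J_\Phi=J_r\cup J_{\nabla r}$ up to a null set. Proposition~\ref{p:surf} thus gives the lower bound for the surface term.

For $s\in(0,1)$ consider on $\om\times(-\frac12,\frac12-s)$ the functions
\[
b_\rho:=\one_{H_\rho^s}\,\frac{y_\rho(\cdot+se_n)-y_\rho}{s\rho}\,,\qquad H_\rho^s:=H_\rho\cap(H_\rho-se_n)\,.
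\]
By~\eqref{e:H} their jump sets have bounded measure. By~\eqref{e:G}, $b_\rho\to F_re_n=b_r$ in measure. Moreover
\[
\nabla_\rho b_\rho=\one_{H_\rho^s}\,R_\rho\,\frac{G_\rho(\cdot+se_n)-G_\rho}s
\]
is bounded in $L^2$. By (R3), $G''(\cdot+se_n)-G''=s\,\II_r$ for every $s$. Hence $G''=G_0(x')+x_n\II_r$ for some $G_0\in L^2(\om;\M^{n-1})$. The right-hand side of~\eqref{e:bulk} is therefore at least $\frac1{24}\int_\om\C_0\II_r\cdot\II_r$.

Conversely, for $r\in\mathcal K(\om)$ and $\chi\in C^\infty(\overline\Om;\R^n)$, let $y_\rho:=r+\rho x_nb_r+\rho^2F_r\chi$. Then $y_\rho-r\to0$ uniformly, and $J_{y_\rho}\subset(J_r\cup J_{\nabla r})\times I$ up to a null set. Furthermore,
\[
\rho^{-1}(F_r^T\nabla_\rho y_\rho-\Id)\to x_nF_r^T(\nabla b_r\,|\,0)+\partial_n\chi\otimes e_n\qquad\text{in }L^2\,.
\]
The upper left block of the limit is $x_n\II_r$. We conclude as in Step 4 of the previous proof.
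\end{proof}

Finally, we record the consequence for minimum problems with a confining term.

\begin{corollary}\label{c:min}
Let $g\in L^2(\Om;\R^n)$. Under the assumptions of Theorem~\ref{t:small},
\[
\inf_u\big(\E_\rho(u)+\|u-g\|_{L^2}^2\big)\to\min_u\big(\E_0^\kappa(u)+\|u-g\|_{L^2}^2\big)\,.
\]
Every sequence of almost minimizers, with errors tending to zero, has a subsequence converging in measure to a minimizer of the limit problem. Under the assumptions of Theorem~\ref{t:bend}, the same holds for $\mathcal G_\rho$ and $\mathcal G_0$.
\end{corollary}

\begin{proof}
By comparison with the undeformed plate, almost minimizers have bounded energy and are bounded in $L^2$. They are therefore relatively compact in measure. The added term is lower semicontinuous by Fatou's lemma. If the limit is in $L^2$, the recovery sequences constructed above converge in $L^2$, so the added term converges along them.
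\end{proof}

\end{document}
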